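# The moonshine module is determined by a single symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Frenkel–Lepowsky–Meurman uniqueness conjecture for every unitary vertex operator algebra that has a nontrivial automorphism. We also prove that the shorter moonshine module is unique among unitary vertex operator superalgebras. The main step shows that one idempotent of central charge 1/2 in the Griess algebra forces the existence of two orthogonal ones.

## 1. Introduction

Call a vertex operator algebra (VOA) $V$ an *FLM algebra* if it is strongly rational and holomorphic, has central charge 24, and has $V_1=0$. Frenkel, Lepowsky and Meurman [FLM] conjectured that the moonshine module $V^\natural$ is the only one. This is the remaining open case in the classification of holomorphic VOAs of central charge 24; see [CC] for a recent account.

Dong, Li, Mason and Norton [DLMN] studied $V^\natural$ through the idempotents of its Griess algebra and the Virasoro subalgebras they generate. The basic example is an *Ising vector* $e$, which generates $L(\frac12,0)$ and defines a Miyamoto involution $\tau_e$. The conjecture was known under each of the following extra hypotheses:

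* $V_2$ is isomorphic to the Griess algebra of the Monster (Dong–Griess–Lam [DGL]);
* $V$ has 48 mutually orthogonal Ising vectors (Lam–Yamauchi [LY]);
* $V$ has **two** orthogonal Ising vectors (Abe–Lam–Yamada [ALY, Theorem A.1]).

Two orthogonal Ising vectors produce an orbifold isomorphic to the Leech lattice VOA. With only one, the orbifold by $\tau_e$ is $V$ again. For this reason the Höhn–Möller classification [HM] of holomorphic vertex operator superalgebras of central charge at most 24 is conditional on the uniqueness of Höhn's shorter moonshine module $VB^\natural$ [H1].

In a unitary VOA, *real* means fixed by the antilinear involution $\theta$. Our results are as follows.

**Theorem A.** *Let $V$ be an FLM algebra with an Ising vector $e$. Suppose that $V^{\tau_e}$ has a unitary structure in which $e$ is real. Then $V\cong V^\natural$.*

**Theorem B.** *A unitary FLM algebra with a nontrivial automorphism is isomorphic to $V^\natural$.*

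**Theorem C.** *Let $W$ be a unitary holomorphic vertex operator superalgebra of central charge $23\frac12$ with $W_{1/2}=W_1=0$. Assume it is nice in the sense of [HM], that is, strongly rational with positively graded canonically twisted modules. Then $W\cong VB^\natural$.*

So the list in [HM] contains all unitary examples with nonzero odd part.

**Corollary D.** *A unitary FLM algebra whose real Griess algebra has an associative subalgebra of dimension at least 35 is isomorphic to $V^\natural$.*

The subalgebras of dimensions 36 and 48 in [DLMN] therefore characterize $V^\natural$ among unitary FLM algebras.

We do not prove the full conjecture. What remains in the unitary case is to exclude an FLM algebra with trivial automorphism group.

**Method.** The further Ising vectors we want correspond to the real solutions of an overdetermined system of cubic equations in 4371 variables. Using trace formulas, we construct a functional on octic polynomials that behaves like summation over these solutions. We prove that the associated multiplication operators commute. Their joint eigenvalues then give actual solutions. This is in the spirit of the flat extension method of Curto and Fialkow [CF].

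Sections 3–8 prove Theorems A and C and Corollary D. Sections 9–10 deduce Theorem B.

## 2. Trace formulas

The space $V_2$ has the commutative product $ab=a_{(1)}b$ and the invariant form $(a,b)\mathbf 1=a_{(3)}b$. A *Virasoro vector* is an $e\ne0$ with $e^2=2e$; its central charge is $2(e,e)$. In a unitary VOA, a real Virasoro vector is either an Ising vector or has central charge at least $7/10$.

Put $a*b=a_{(0)}b-\frac12L_{-1}(ab)\in V_3$. For real vectors the commutator formula gives the scalar product
$$(a*b,\,c*d)=(ac,bd)-(ad,bc).\tag{2.1}$$
In particular we have Norton's inequality $(a^2,b^2)\ge(ab,ab)$.

The Matsuo–Norton formulas [Ma, Theorem 2.1] give the trace on $V_2$ of a product of up to five multiplication operators. They hold in every FLM algebra. Indeed, the derivation in [Ma, §2.3] needs only that, for a vector of weight at most 10, the trace of its zero mode depends only on its projection to the Virasoro subalgebra. This is supplied by [H2, Theorem 3.1].

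We need the following cases. Let $e$ be a Virasoro vector with $(e,e)=\beta$, and let $ea=0$. Put $n=(a,\omega_V)$, $m=(a,a)$, $k=(a,a^2)$, $E=e_{(1)}$ and $\langle i,j\rangle=\operatorname{Tr}_{V_2}E^ia_{(1)}^j$. Then
$$\begin{aligned}
\langle0,1\rangle&=32814n,&\langle0,2\rangle&=4620m+5084n^2,\\
\langle1,1\rangle&=5084\beta n,&\langle1,2\rangle&=\beta(620m+744n^2),\\
\langle2,1\rangle&=(620\beta+744\beta^2)n,&\langle2,2\rangle&=(52\beta+80\beta^2)m+(80\beta+104\beta^2)n^2,\\
\langle3,1\rangle&=(228\beta+240\beta^2+104\beta^3)n,&\langle1,3\rangle&=\beta(114k+240mn+104n^3),
\end{aligned}$$
$$\begin{aligned}
\langle3,2\rangle&=(16\beta+18\beta^2+10\beta^3)m+(28\beta+30\beta^2+14\beta^3)n^2,\\
\langle2,3\rangle&=(8\beta+14\beta^2)k+(18\beta+30\beta^2)mn+(10\beta+14\beta^2)n^3.
\end{aligned}$$

## 3. The structure attached to one Ising vector

Assume the hypotheses of Theorem A. The eigenvalues of $E$ on $e^\perp\subset V_2$ lie in $\{0,\frac12,\frac1{16}\}$. Let $B$ and $U$ be the real eigenspaces for $0$ and $\frac12$. They are Euclidean spaces. Put $\omega=\omega_V-e\in B$, so that $(\omega,\omega)=47/4$.

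For $a\in B$, let $R_a$ be multiplication by $a$ on $U$. Thus $R_\omega=3/2$. For $x,y\in U$ we have $xy=x\circ y+2(x,y)e$, where $x\circ y\in B$ and $(x\circ y,a)=(R_ax,y)$.

Fix an orthonormal basis $(\epsilon_i)$ of $U$. The adjoint of $R$ is $R^*X=\sum X\epsilon_i\circ\epsilon_i$. For a variable $u\in U$, write
$$q=(u,u),\qquad t=u\circ u,\qquad A=R_t.$$

**Lemma 3.1.** *The form $(x\circ y,z\circ w)$ is totally symmetric, and*
$$t(u\circ z)=u\circ Az+\tfrac13Au\circ z,\tag{3.1}$$
$$2(u\circ z)(u\circ z')+t(z\circ z')=z\circ Az'+Az\circ z'+2u\circ R_{u\circ z'}z.\tag{3.2}$$
*Moreover $\dim U=4371$, and*
$$\begin{gathered}R^*1=558\omega,\qquad R^*R_a=38a+68(a,\omega)\omega,\\
R^*(R_aR_b)=5ab+4\big[(a,b)\omega+(a,\omega)b+(b,\omega)a\big]+8(a,\omega)(b,\omega)\omega .\end{gathered}\tag{3.3}$$
*Finally,*
$$\operatorname{Tr}(R_aR_bR_cR_d)+(ac,bd)\ \text{ is totally symmetric in }a,b,c,d\in B.\tag{3.4}$$

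*Proof.* The algebra $V^{\tau_e}$ is the even part of the tensor product of a free fermion with a vertex operator superalgebra $W$ [H1, Y]. Here $W_{1/2}=W_1=0$, $W_{3/2}=U_{\mathbb C}$ and $W_2=B_{\mathbb C}$. After scaling the identification, $x\circ y=x_{(0)}y$ in $W$.

Apply $[x_{(1)},y_{(0)}]_+=(x\circ y)_{(1)}$ to $z$. This gives $R_{y\circ z}x=R_{x\circ y}z$, which is the total symmetry.

Next, $u_{(0)}t=\frac12t_{(0)}u$, so skew symmetry gives $t_{(0)}u=\frac23L_{-1}Au$. Hence $[t_{(1)},u_{(0)}]=\frac13(Au)_{(0)}$. This proves (3.1), and (3.2) is its derivative.

On $e^\perp$, the projections to $U$ and $B$ are $(32E^2-2E)/7$ and $1-18E+32E^2$. Section 2 with $\beta=\frac14$ now gives (3.3), and $\operatorname{Tr}R_\omega$ gives $\dim U$. It also gives $\operatorname{Tr}_Ba_{(1)}=16384(a,\omega)$, and $\operatorname{Tr}_Ba_{(1)}^2=2406(a,a)$ when $a\perp\omega$.

By (2.1), the vectors $\epsilon_i*\epsilon_j$ with $i<j$ are orthonormal, and $(a*b,\epsilon_i*\epsilon_j)=[R_a,R_b]_{ij}$. Bessel's inequality gives
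$$\operatorname{Tr}(R_a^2R_b^2)-\operatorname{Tr}(R_aR_bR_aR_b)\le(a^2,b^2)-(ab,ab).$$
Take a unit vector $a\perp\omega$ and sum over an orthonormal basis of vectors $b\in B$. Since $\sum R_b^2=837$, the left side sums to $837\cdot38-38^2=30362$. The right side sums to $32768-2406=30362$.

So equality always holds, and every $a*b$ lies in the span of the $\epsilon_i*\epsilon_j$. Hence $(a*b,c*d)=-\frac12\operatorname{Tr}([R_a,R_b][R_c,R_d])$, which gives (3.4). ∎

We use the total symmetry of $(x\circ y,z\circ w)$ without further comment.

## 4. The cubic equations

Put
$$\lambda=\tfrac{45}7,\qquad\mu=\tfrac37,\qquad\tilde A=A-\mu q-6uu^T.$$
Let $I\subset\mathbb R[U]$ be the homogeneous ideal generated by the components of the cubics $u\circ\tilde Az$, for $z\in U$. Our aim is to find real zeros of $I$.

We write $\equiv$ for congruence modulo $I$, and we often omit the powers of $q$ that make a formula homogeneous. We write $\approx$ for congruence modulo $I+(q)$.

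**Lemma 4.1.** *For $z,z'\in U$ and $b\in B$:*

1. $Au\equiv\lambda u$, $\ t^2\equiv\frac{60}7t$, $\ A^2\equiv\mu A+6\lambda uu^T$, *and* $AR_bu\equiv\mu R_bu+6(b,t)u$.
2. $t(u\circ z)\equiv\frac{18}7u\circ z+6(u,z)t$ *and* $AR_{u\circ z}\equiv\mu R_{u\circ z}+6u(Az)^T$.
3. $t(z\circ\tilde Az')\equiv Az\circ\tilde Az'$.
4. $t(tb)\equiv\mu\,tb+\frac{90}7u\circ R_bu-2(t,b)t$.

*Proof.* The generators of $I$ say that $\tilde AR_bu\equiv0$ for all $b$. Taking $b=\omega$ gives $Au\equiv\lambda u$. Taking $b=z\circ z'$ gives $\tilde AR_{u\circ z}\equiv0$, and hence $\tilde AA\equiv0$. With (3.1), this proves (1) and (2). For (3), replace $z'$ by $\tilde Az'$ in (3.2).

Summing (3) gives $t\,R^*(R_b\tilde A)\equiv R^*(AR_b\tilde A)$. Put $j=u\circ R_bu$. By (3.3), the left side is congruent to
$$5t(tb)-\tfrac{72}7tb-\tfrac{108}7j-28(t,b)t.$$
By (3.4), $R^*(AR_bA)=R^*(A^2R_b)+t(tb)-t^2b$. So the right side is congruent to
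$$t(tb)-\tfrac{60}7tb+36j-36(t,b)t.$$
Comparing the two gives (4). ∎

For two variables $r,s\in U$ we use the notation
$$a=r\circ r,\quad c=s\circ s,\quad A=R_a,\quad C=R_c,\quad M=R_{r\circ s},$$
$$x=(r,s),\quad y=(a,c),\quad v=As,\quad w=Cr.$$
Congruences are taken in both variables. Matrices carry the Hilbert–Schmidt product.

**Lemma 4.2.** *We have $(v,s)=(w,r)=y$, $\ (v,r)\equiv(w,s)\equiv\lambda x$, and*
$$|v|^2\equiv|w|^2\equiv\mu y+6\lambda x^2,\qquad(v,w)\equiv(6y+\mu\lambda)x,$$
$$\tfrac12\|[A,C]\|^2\equiv2y^2+(3150y-24300x^2)/49,$$
$$7y^2\equiv36x^2y+\tfrac97y+\tfrac{2430}{49}x^2.\tag{4.1}$$

*Proof.* Lemma 4.1(1) gives the scalar products. Part (4) gives $(ac,ac)\equiv\frac{180}{49}y+\frac{90}7|w|^2-2y^2$, and (3.4) then gives the norm of $[A,C]$.

Put $m=r\circ s$. By (3.4),
$$\operatorname{Tr}(AM^2C)-\operatorname{Tr}(AMCM)=(m^2,ac)-(am,cm).$$
By Lemma 4.1(2), the left side is congruent to $36x(v,w)-36y^2$, and
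$$(am,cm)\equiv36x^2y+(324y+9720x^2)/49.$$
By (3.2), $m^2=s\circ v+r\circ w-\frac12ac$. Therefore
$$(m^2,ac)\equiv13y^2-(117y+2430x^2)/49.$$
Substitution gives (4.1). ∎

**Lemma 4.3.** $\ 36(u,z)(u,z')\,t\approx Az\circ Az'+(z,Az')\,t$.

*Proof.* Put $m=u\circ z$. By (3.4),
$$\operatorname{Tr}(AR_m^2R_b)+(tm,mb)=\operatorname{Tr}(AR_mR_bR_m)+(tm^2,b).$$
By Lemma 4.1(2), the first three terms are $\approx216(u,z)^2(t,b)$, $36(u,z)^2(t,b)$ and $6(Az\circ Az,b)$. By (3.2) and Lemma 4.1, $tm^2\approx Az\circ Az+7(z,Az)t$. Divide by 7 and polarize. ∎

In two variables we have $Aw\approx6yr$ and $Cv\approx6ys$. Lemma 4.3 therefore gives
$$36xy\,r\approx7y\,v,\qquad36xy\,s\approx7y\,w,\qquad36x^2y\approx7y^2.\tag{4.2}$$

## 5. A functional vanishing on the ideal

### 5.1 Cubic tensors

Identify $U\otimes B$ with $\operatorname{Hom}(U,B)$. Define self-adjoint operators $P,S$ on this space, and a map $\iota:U\to U\otimes B$, by
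$$P(z\otimes b)(z')=z\circ R_bz',\qquad S(z\otimes b)(z')=b(z\circ z'),\qquad\iota(z)(z')=z\circ z'.$$
Then $\iota^*(z\otimes b)=R_bz$ and $\iota^*\iota=837$. Also
$$P(z\otimes\omega)=\tfrac32\iota z,\qquad P\iota z=38\iota z+102z\otimes\omega,\qquad S\iota z=317\iota z+102z\otimes\omega.\tag{5.1}$$
The last formula comes from summing (3.2) over $z=z'=\epsilon_i$.

Let $d:S^3U\to U\otimes B$ send $u^{\otimes3}$ to $u\otimes t$. Then $3dd^*=1\otimes R^*R+2P$. By (5.1), $dd^*$ acts invertibly on $\Sigma=U\otimes\omega+\iota U$. So there is an orthogonal, $P$-stable decomposition $\operatorname{Im}d=\Sigma\oplus\mathcal W$.

On $\mathcal W$ we have $S=P$ by (3.1), and $P^2=5S+6$ by (3.3). Thus $\mathcal W=\mathcal W_6\oplus\mathcal W_{-1}$, where the subscript is the eigenvalue of $P$.

### 5.2 The functional

Put $p_k=(u,A^ku)$ and
$$t_1=u\circ Au,\quad t_2=u\circ A^2u,\quad t_3=Au\circ Au,\quad t_4=R^*(A^3).$$
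Define a $B$-valued sextic by
$$F(u)=t_4+\tfrac43t_2-\tfrac29t_3+\varphi\,\omega,\qquad\varphi=\tfrac{28}3p_2+12qp_1+18q^3.$$
Let $\mathcal P_k$ be the space of forms of degree $k$ on $U$.

**Proposition 5.1.** *There is a linear functional $L$ on $\mathcal P_8$, in the variable $r$, such that*
$$L[(r,u)^6\,r\circ r]=\tfrac{45}{4802}F(u)\qquad\text{and}\qquad L(I_8)=0.$$

*Proof.* Put $\mathcal Df=R^*(\operatorname{Hess}f)$. Then $\mathcal D(r,u)^8=56(r,u)^6\,r\circ r$. So for the first assertion we must write $F$ as $\mathcal Df$ for an octic $f$.

We have $\mathcal D(fg)=f\mathcal Dg+g\mathcal Df+2\nabla f\circ\nabla g$ and
$$\operatorname{Hess}p_1=12A,\qquad\operatorname{Hess}p_2=18A^2+12R_{t_1},$$
$$\operatorname{Hess}p_3=18A^3+12R_{t_2}+2R_{t_3}+12(AR_{t_1}+R_{t_1}A).$$
By (3.1), $t^2=\frac43t_1$ and $tt_1=t_2+\frac13t_3$. In particular,
$$R^*(A^2)=\tfrac{20}3t_1+12qt+(4p_1+18q^2)\omega.$$
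With (3.3), these formulas give the last five rows of the following table of coefficients of $\mathcal Df$.

| $f$ | $t_4$ | $t_2$ | $t_3$ | $qt_1$ | $p_1t$ | $q^2t$ | $p_2\omega$ | $qp_1\omega$ | $q^3\omega$ |
|---|---|---|---|---|---|---|---|---|---|
| $\operatorname{Tr}A^4$ | 560 | 2752/3 | −736/9 | 896 | 416 | 2160 | 20992/3 | 17952 | 27216 |
| $p_3$ | 18 | 576 | 116 | 144 | 144 | 0 | 1524 | 432 | 0 |
| $p_1^2$ | 0 | 0 | 32 | 0 | 912 | 0 | 0 | 2448 | 0 |
| $qp_2$ | 0 | 24 | 0 | 576 | 0 | 216 | 1116 | 1296 | 324 |
| $q^2p_1$ | 0 | 0 | 0 | 32 | 8 | 456 | 0 | 2232 | 1224 |
| $q^4$ | 0 | 0 | 0 | 0 | 0 | 48 | 0 | 0 | 4464 |

For the first row, put $N(z)=R^*(A^2R_{u\circ z}-AR_{u\circ z}A)$. By (3.4), $N(z)=t^2(u\circ z)-t(t(u\circ z))$. By (3.1) and (3.2), this equals
$$N(z)=\tfrac13Au\circ Az+\tfrac43u\circ R_{t_1}z+\tfrac23A^2u\circ z-t(Au\circ z)-u\circ A^2z.\tag{5.2}$$
Hence $(N(z),u\circ z)=(z,N_0z)$, where $N_0=-A^3+\frac23AR_{t_1}+\frac23R_{t_2}-\frac13R_{t_3}$. Differentiating twice gives
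$$\mathcal D\operatorname{Tr}A^4=8R^*R_{t_4}+48\vartheta-16R^*N_0,\qquad\vartheta=\sum_{i,j}(A^2)_{ij}R^*(R_{u\circ\epsilon_i}R_{u\circ\epsilon_j}).$$
From (3.2) and (3.3) we obtain
$$\begin{aligned}
(t_4,\omega)&=10p_2+27qp_1+\tfrac{81}2q^3,\\
\vartheta&=5t_4+\tfrac{86}3t_2-\tfrac{50}9t_3+20qt_1+10p_1t+45q^2t+(\tfrac{134}3p_2+72qp_1+108q^3)\omega,\\
R^*N_0&=-t_4+\tfrac{86}3t_2-\tfrac{104}9t_3+4qt_1+4p_1t+(\tfrac{110}3p_2+12qp_1)\omega.
\end{aligned}$$
This gives the first row. The combination of the six rows with coefficients
$$9117,\ -2312,\ -3486,\ -11656,\ -35064,\ -24705$$
is $5063904\,F$. So $L$ exists.

Now put $f_6=\frac23(F,\omega)=\frac{56}9(13p_2+18qp_1+27q^3)$. The condition $L(I_8)=0$ says that
$$(P-6)\nabla F-\mu\,\iota\nabla f_6=0.\tag{5.3}$$
Let $Z(z)=u\circ A^2z$. Then
$$\nabla t_4=6PZ-2N,\qquad\nabla t_2=\iota A^2u+3Z+2P(u\otimes t_1),\qquad\nabla t_3=6P(Au\otimes t).$$
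Using (5.2), we get
$$\nabla F=6(P+1)Z+2(S-P)(Au\otimes t)+\nabla\varphi\otimes\omega.\tag{5.4}$$
This is orthogonal to $\mathcal W_{-1}$. It lies in $\operatorname{Im}d$, because $F=\mathcal Df$. So the left side of (5.3) lies in $\Sigma$.

By (5.1), its products with $z\otimes\omega$ and $\iota z$ are $\frac32$ and $32$ times $(\iota^*\nabla F-\lambda\nabla f_6,z)$. Finally, (5.1) and (5.4) give
$$\iota^*\nabla F=3036A^2u+2808qAu+1404p_1u+6318q^2u+\tfrac32\nabla\varphi=\lambda\nabla f_6 .$$
This proves (5.3). ∎

Extend $L$ to lower even degrees by multiplying by powers of $q$. Put $m_k(u)=L[(r,u)^k]$. Taking Laplacians gives
$$m_6=\tfrac{20}{343}(13p_2+18qp_1+27q^3),\quad m_4=\tfrac{216}{49}(131p_1+408q^2),\quad m_2=3105000\,q,$$
and $m_0=13571955000$.

**Lemma 5.2.** *The form $L[pp']$ on $\mathcal P_3$ is positive semidefinite with radical $I_3$. For some constant $\kappa$, the kernel*
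$$\delta(r,s)=\tfrac{343}{216}\big(x^3-\tfrac5{84}xy\big)+\kappa\,q(r)q(s)\,x$$
*satisfies $L_s[\delta(r,s)p(s)]\equiv p(r)$ for all $p\in\mathcal P_3$.*

*Proof.* Identify $\mathcal P_3$ with
$$S^3U=\ker d\oplus d^*\mathcal W_6\oplus d^*\mathcal W_{-1}\oplus d^*\Sigma.$$
Polarizing $m_6$ shows that the form is given by the operator $\frac{18}{343}\big(12+d^*(12+13P)d\big)$, plus terms supported on $d^*\Sigma$. On the first three summands, $d^*d$ acts as $0,\frac{50}3,12$. So the form acts on them as $\frac{216}{343}$ times $1,126,0$.

The third summand lies in $I_3$, since $P-6$ is invertible on $\mathcal W_{-1}$ and $\iota^*$ vanishes there. The fourth is congruent modulo $I$ to $q\mathcal P_1$, where the form is positive definite. This proves the first claim.

The kernel $xy$ represents $d^*d$, and $1-\frac5{84}\cdot\frac{50}3=\frac1{126}$. So $\delta$ reproduces the first two summands. It acts on $q\mathcal P_1$ by a scalar modulo $I$, and we choose $\kappa$ to make this scalar 1. ∎

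## 6. Positivity in degree four

Let $\mathcal T\subset\mathbb R[U]$ be the ideal generated by the components of $t$. It contains $I$ and $q$. For the standard (Fischer) scalar product on polynomials, $\mathcal D$ is adjoint to multiplication by $t$. Hence $\mathcal D$ is injective on $\mathcal T$.

For a functional $\xi$ on $\mathcal P_4$, put $\xi^\sharp(s)=\xi_r[x^4]$. Call $\xi$ *null* if it vanishes on $I_4+q\mathcal P_2$ and $\xi^\sharp\in\mathcal T_4$.

**Lemma 6.1.** *A null functional $\xi$ is determined by $\xi[t\otimes t]$, and*
$$\xi_r[x^4]=\xi_r\big[\tfrac1{10}x^2y-\tfrac1{720}y^2\big]\quad\text{for all }s.\tag{6.1}$$

*Proof.* Apply $\mathcal D$ in the variable $s$, and compute modulo $I+(q)$ in $r$ only. By Lemma 4.3,
$$\mathcal Dx^4=12x^2a,\qquad\mathcal D(x^2y)\approx(2y+124x^2)a,$$
$$\mathcal Dy^2\approx152ya+8v\circ v\approx(144y+288x^2)a.$$
So the two sides of (6.1) have the same image under $\mathcal D$. Both lie in $\mathcal T_4$, so they are equal. Lemma 4.3 also expresses $\mathcal D\xi^\sharp$ in terms of $\xi[t\otimes t]$, which proves the first claim. ∎

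The formula for $m_4$ shows that $L[gg']$ is positive definite on $q\mathcal P_2$. Let $\mathcal T^0$ be the orthogonal complement of $q\mathcal P_2$ in $\mathcal T_4$ for this form.

**Lemma 6.2.** *For $g\in\mathcal T^0$, the functional $\xi_g=L[g\,\cdot\,]$ is null. The form $L[gg']$ is positive semidefinite on $\mathcal T_4$.*

*Proof.* By (5.4), the first derivatives of $F$ lie in the ideal $\mathcal T^2$. So its second derivatives lie in $\mathcal T$. The polynomial $\xi_g^\sharp$ is a linear combination of components of these second derivatives. Thus $\xi_g$ is null.

Conversely, let $\xi\neq0$ be null. Since $\operatorname{Hess}m_6\approx0$, we have $\xi^\sharp\in\mathcal T^0$. By (6.1) and (4.2), $\xi^\sharp\approx\frac{13}{140}\xi_r[x^2y]$. So $L[(\xi^\sharp)^2]$ is a positive multiple of the value of $\xi\otimes\xi$ on the coefficient of $\varepsilon^2$ in $(a,F(s+\varepsilon r))$.

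Here $(a,\omega)\approx0$, and the terms $t_4,t_2,t_3$ contribute, respectively,
$$\begin{aligned}
\operatorname{Tr}(ACAC)+8\operatorname{Tr}(AM^2C)+4\operatorname{Tr}(AMCM)&\approx(-2+336+144)y^2,\\
3(v,Cv)+6(v,Mw)&\approx60y^2,\\
9(w,Aw)&\approx54y^2.
\end{aligned}$$
The total is $(478+80-12)y^2=546y^2$. Since $(\xi\otimes\xi)[y^2]=\|\xi[t\otimes t]\|^2>0$, we get $L[(\xi^\sharp)^2]>0$.

It follows that $\xi\mapsto\xi_{\xi^\sharp}$ is injective on null functionals, hence bijective. So each $g\in\mathcal T^0$ differs from some $\xi^\sharp$ by an element of the radical. ∎

## 7. The key symmetry

Let $\nu$ be the following measure on pairs $(x^2,y)$.

| $(x^2,y)$ | $(1,\frac{45}7)$ | $(\frac1{49},\frac{27}{49})$ | $(\frac1{784},\frac{45}{196})$ | $(0,0)$ | $(0,\frac9{49})$ |
|---|---|---|---|---|---|
| mass | 1 | 3968055 | 2370830336 | 23113728 | 11174042880 |

The masses are the subdegrees of the Baby Monster acting on its transpositions [Hi]. We use them only as numbers.

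**Lemma 7.1.** *If $i+j\le4$ and $(i,j)\ne(4,0)$, then $(L\otimes L)[x^{2i}y^j]=m_0\int x^{2i}y^j\,d\nu$.*

*Proof.* All five points satisfy (4.1). Using (4.1), we reduce to the cases $i\le3$, $j\le1$. Now $L_s[x^{2i}]=m_{2i}(r)$ and
$$L_s[x^{2i}y]=\frac{(a,\mathcal Dm_{2i+2}(r))}{(2i+2)(2i+1)}.$$
By Lemma 4.1(1) and $\operatorname{Tr}A=837q$, we have $p_k\equiv\lambda^k$ and $\operatorname{Tr}A^4\equiv\lambda^4+1938\mu^4$. So these polynomials are congruent to the following constants.

| $i$ | 0 | 1 | 2 | 3 |
|---|---|---|---|---|
| $j=0$ | 13571955000 | 3105000 | $1890216/7^3$ | $666360/7^5$ |
| $j=1$ | 2598885000 | $36207000/7^2$ | $30297240/7^5$ | $21529800/7^7$ |

These are the corresponding moments of $\nu$. ∎

Write $r\wedge s=rs^T-sr^T$.

**Proposition 7.2.** *For $g,g'\in\mathcal T^0$, the functional $\xi_g\otimes\xi_{g'}$ annihilates $\delta(r,s)\,r\wedge s$.*

*Proof.* Write $\sim$ for equality after applying $\xi_g\otimes\xi_{g'}$.

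*Step 1: two relations.* Consider
$$G_1=7x\,v\wedge w-\big(12y-\tfrac{135}{49}\big)x\,r\wedge s,$$
$$G_2=\big(36x^2-y+\tfrac9{49}\big)[A,C]-\tfrac{24}7\big(12y-\tfrac{135}{49}\big)x\,r\wedge s.$$
After homogenizing, their entries lie in $\mathcal T_4\otimes\mathcal T_4$. Lemma 4.2 gives $\|[A,C]\|^2$, and also
$$\tfrac12\|r\wedge s\|^2=1-x^2,\qquad\tfrac12\|v\wedge w\|^2\equiv|v|^4-(v,w)^2,$$
$$\tfrac12(v\wedge w,r\wedge s)\equiv\lambda^2x^2-y^2,\qquad\tfrac12([A,C],r\wedge s)\equiv6x(\lambda-y).$$
So each $\|G_k\|^2$ is congruent to a combination of the monomials in Lemma 7.1. These combinations vanish at all five points:

* At the first point, all the displayed quantities and $\|[A,C]\|^2$ vanish.
* At the second, $G_1$ and $G_2$ are multiples of $v\wedge w-\frac{27}{49}r\wedge s$ and $[A,C]-36x\,r\wedge s$. The formulas give both of these norm zero.
* At the third, both bracketed scalars vanish, and so does $\|v\wedge w\|^2$.
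* At the last two, $x=0$, and either $\|[A,C]\|^2$ or its coefficient vanishes.

Thus $(L\otimes L)\|G_k\|^2=0$. By Lemma 6.2 and Cauchy–Schwarz, $G_k\sim0$.

Put $K=y\,vs^T$ and $\hat K=K-K^T$. By (4.2), $K\sim y\,rw^T\sim\frac{36}7xy\,rs^T$. Null functionals kill multiples of $q$, so we obtain
$$x\,v\wedge w\sim\tfrac13\hat K,\qquad(36x^2-y)[A,C]\sim8\hat K.\tag{7.1}$$

*Step 2: expanding $\delta$.* The gradient of (6.1) in $s$ gives
$$x^3rs^T\sim\tfrac1{20}(x^2v+xy\,r)s^T-\tfrac1{720}K\sim\tfrac1{20}x^2vs^T+\tfrac1{120}K.$$
Exchange $r$ and $s$ in (6.1) and take the Hessian in $r$. This shows that $\xi_{g'}$ takes the same value on $x^2ss^T$ as on
$$\tfrac1{60}\big[y\,ss^T+x^2C+2x(sw^T+ws^T)\big]-\tfrac1{2160}\big[yC+2ww^T\big].$$
Multiply on the left by $A$ and use $Aw\approx6yr$. We get
$$x^2vs^T\sim\tfrac1{60}\big[(x^2-\tfrac1{36}y)AC+2x\,vw^T+3K\big].$$
Combining these formulas,
$$43200\big(x^3-\tfrac5{84}xy\big)rs^T\sim(36x^2-y)AC+72x\,vw^T-32K.$$
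Subtract the transpose. By (7.1), the right side becomes $(8+24-32)\hat K=0$. ∎

## 8. Proofs of Theorems A and C and Corollary D

**Commuting operators.** Give $\mathcal A=\mathcal P_3/I_3$ the Euclidean structure of Lemma 5.2. For $f\in\mathcal P_5$, define $[f]\in\mathcal A$ by $([f],p)=L[fp]$. Then
$$([f],[f'])=(L\otimes L)[f(r)\delta(r,s)f'(s)].$$

For $g,g'\in\mathcal T_4$ and linear forms $\ell,\ell'$, we claim that
$$([g\ell],[g'\ell'])=([g\ell'],[g'\ell]).\tag{8.1}$$
If $g=qh$, both sides equal $L[hg'\ell\ell']$, and similarly if $g'\in q\mathcal P_2$. If $g,g'\in\mathcal T^0$, the claim is Proposition 7.2.

For $b\in B$, define a self-adjoint operator on $\mathcal A$ by $T_bp=[(b,t)p]$. By (8.1), the expression
$$(T_b(\ell_1\ell_2\ell_3),\,T_{b'}(\ell_4\ell_5\ell_6))$$
is unchanged when $\ell_3$ and $\ell_6$ are exchanged. It is therefore symmetric in all six forms. Hence $T_bT_{b'}$ is self-adjoint, and **the operators $T_b$ commute**.

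**Real zeros of $I$.** Let $\psi$ be a unit joint eigenvector, with $T_b\psi=(b,t_0)\psi$. Then $(t_0,\omega)=\frac32$, and
$$L[\psi\,(b,t)\,p]=(b,t_0)L[\psi p]\qquad(p\in\mathcal P_3).$$
Put $A_0=R_{t_0}$ and $\rho=L[\psi\,r]\in U$. Applying $L[\psi\,\cdot\,]$ to the generators of $I$ gives
$$\rho\circ(A_0-\mu)z=6(\rho,z)t_0\qquad(z\in U).\tag{8.2}$$
The congruence $6\lambda rr^T\equiv A^2-\mu A$ gives
$$6\lambda\,L[\psi\,r^{\otimes3}]=(A_0^2-\mu A_0)\otimes\rho.\tag{8.3}$$
Since $\psi\neq0$, it follows that $\rho\ne0$. Put $r_\psi=\rho/|\rho|$.

Pairing (8.2) with $\omega$ gives $A_0\rho=\lambda\rho$. Taking $z=\rho$ then gives $t_0=r_\psi\circ r_\psi$. So (8.2) says that $r_\psi$ is a zero of $I$, and (8.3) says that $(\psi,p)=|\rho|\,p(r_\psi)$.

Now expand in an orthonormal joint eigenbasis. We obtain
$$L[f]=\sum_\psi|\rho_\psi|^2f(r_\psi)\qquad(f\in\mathcal T_8).$$
So Lemma 7.1 describes a positive measure on pairs of real unit zeros of $I$.

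**Two orthogonal Ising vectors.** Put $\ell=x^2-\frac5{84}y+\frac{17}{1372}$. On pairs of unit zeros we have $y\le\lambda$, because $(a,a)=(c,c)=\lambda$. The nonnegative function $x^2\ell^2(\lambda-y)$ has $\nu$-integral zero, so it vanishes on all our pairs.

The line $\ell=0$ meets the conic (4.1) only in the second and third points of $\nu$. Also $\int x^2(\lambda-y)(y-\frac{45}{196})\,d\nu>0$. Hence some pair $r,s$ has $x^2=\frac1{49}$ and $y=\frac{27}{49}$. Replacing $s$ by $-s$ if necessary, we may take $x=-\frac17$.

For a real unit zero $r$ of $I$, put
$$f_r=\tfrac18e+\tfrac7{48}\,r\circ r+\tfrac{\sqrt7}8\,r\in V_2.$$
Lemma 4.1(1) gives $f_r^2=2f_r$, and
$$(f_r,f_s)=\tfrac1{256}+\tfrac{49}{2304}y+\tfrac7{64}x.$$
This equals $\frac14$ when $s=r$, and $0$ for the pair just found. So $f_r$ and $f_s$ are orthogonal Ising vectors in the unitary VOA $V^{\tau_e}$. By [ALY, Theorem A.1], $V\cong V^\natural$. This proves Theorem A. ∎

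**Proof of Theorem C.** Tensor $W$ with one free fermion, whose conformal vector we call $e$. The even part of the product extends to a holomorphic VOA $V$ of central charge 24, by adding a summand of the canonically twisted module [HM].

The conditions $W_{1/2}=W_1=0$ determine the character of $W$, and hence its twisted character [H1]. They agree with those of $VB^\natural$, so $V_1=0$. The subalgebra $V^{\tau_e}$ is the even part we started with, which is unitary. Theorem A gives $V\cong V^\natural$.

All Ising vectors of $V^\natural$ are conjugate [H3, Lemma 3], and $VB^\natural$ is by definition the superalgebra attached to one of them. So $W\cong VB^\natural$. ∎

**Proof of Corollary D.** A real associative subalgebra is spanned by orthogonal idempotents, because the invariant form is positive definite. The corresponding Virasoro vectors have central charges with sum at most 24. One of them has central charge at most $24/35<7/10$, so it is an Ising vector. Apply Theorem A. ∎

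## 9. From central charge 4/5 to an Ising vector

**Proposition 9.1.** *Let $V$ be a unitary FLM algebra containing the parafermion algebra $K(\mathfrak{sl}_2,3)$, with real conformal vector $e$ of central charge $4/5$. Then $V$ contains a real Ising vector.*

The notation of Sections 3–8 is no longer in force, and we write the product of $V_2$ with a dot. The model for the argument is Norton's 783-dimensional algebra for $3.Fi_{24}$ [N].

**Step 1: the structure constants.** The parafermion algebra has six irreducible modules, of lowest weights $0,\frac25,\frac1{15},\frac1{15},\frac23,\frac23$. The last two are mutually dual simple currents of order three. Let $U$ and $\bar U=\theta U$ be the weight-two parts of their isotypic components in $V$. Both are isotropic, they are dual to each other, and $U\cdot U\subset\bar U$.

Below, $u,x,y\in U$ and $\xi,\eta,\zeta\in\bar U$. Put $xy=\frac32x\cdot y$ and $\xi\eta=\frac32\xi\cdot\eta$. Let $C_x:U\to\bar U$ and $C_\xi:\bar U\to U$ be the corresponding multiplications; we also regard them as symmetric tensors. Write $x\cdot\eta=x\circ\eta+\frac53(x,\eta)e$, with $x\circ\eta\in\ker E$.

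Consider the rational function $\Phi(z)=\langle\xi|Y(\eta,1)Y(x,z)|y\rangle$, and put $w=1-z$. Since the modules are simple currents, its expansion is the product of the parafermion block $\phi$ and a series coming from the commutant. The four-point function of $\mathfrak{sl}_2$ currents at level 3 is $9-6/w+9/w^2$. So $\phi$ is $3-2w+3w^2$ times powers of $z$ and $w$.

Replacing $x$ by $e_{(0)}x$ replaces $\Phi$ by $\Phi\phi'/\phi$, which must also have poles only at $0$ and $1$. Thus $\Phi$ vanishes at the roots of the quadratic. So
$$\Phi=\frac{(3-2w+3w^2)\sum_{i=0}^4c_iw^i}{z^2w^4}.$$
Put $D=(x,\eta)(y,\xi)$ and $D'=(x,\xi)(y,\eta)$. Since $V_1=0$, the expansions at $w=0$ and at infinity give
$$c_0=\tfrac13D,\quad c_1=-\tfrac49D,\quad c_2=\tfrac13(x\cdot\eta,y\cdot\xi)-\tfrac8{27}D,\quad c_3=-\tfrac49D',\quad c_4=\tfrac13D'.$$
At $z=0$ we get $(x\cdot y,\xi\cdot\eta)=4\sum c_i$.

Define operators on $\operatorname{End}U=U\otimes\bar U$ by $H(x\otimes\eta)=C_\eta C_x$ and $\Theta X=(\operatorname{Tr}X)1$. The last equation says that $x\circ\eta$ acts on $U$ as
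$$R_{x\circ\eta}=\tfrac13\big(H+1+\tfrac13\Theta\big)(x\otimes\eta).\tag{9.1}$$

On $e^\perp$, the projection to $U\oplus\bar U$ is $(75E^3-35E^2+2E)/8$. Section 2 with $\beta=\frac25$ gives, for $a,b\in\ker E$,
$$\operatorname{Tr}_UR_a=90(a,\omega_V),\qquad\operatorname{Tr}_UR_aR_b=4(a,b)+10(a,\omega_V)(b,\omega_V).$$
Taking $a=\omega_V-e$ gives $\dim U=783$. Substituting (9.1) gives
$$\operatorname{Tr}(C_\eta C_x)=98(x,\eta),\qquad H^2=10H+11+11\Theta.\tag{9.2}$$

**Step 2: a trace identity.** Let $m:U\otimes U\to\bar U$ be multiplication, so that $mm^*=98$. By (9.2) and $\operatorname{Tr}H=98\cdot783$, the eigenvalues of $H$ are $98,11,-1$, with multiplicities $1,57477,555611$. So we can write $(H+1)X=\sum a_i\operatorname{Tr}(a_iX)$ with Hermitian matrices $a_i$.

The operator $\sum a_i\otimes a_i$ is $m^*m$ plus the flip. The operator $\sum a_i\otimes a_i^T$ is $H+\Theta$. Their cubes have equal traces, since
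$$783\cdot99^3=881^3+57477\cdot11^3-555611.$$
Thus $\sum\operatorname{Tr}(a_ia_ja_k)^2=\sum|\operatorname{Tr}(a_ia_ja_k)|^2$, so every $\operatorname{Tr}(a_ia_ja_k)$ is real. Hence
$$\operatorname{Tr}(X[X',X''])=0\quad\text{for }X,X',X''\in\operatorname{Im}(H+1).\tag{9.3}$$

**Step 3: a symmetric tensor.** On $S^2U$ put $\Gamma=1+\frac12m^*m$, so that $\Gamma^{-1}=1-\frac1{100}m^*m$. Define $Y_\xi:S^2U\to S^2\bar U$ by
$$Y_\xi(u\otimes u)=Y^0+C_z,\qquad Y^0=C_uC_\xi C_u+\tfrac12(u^2\otimes\xi+\xi\otimes u^2),\qquad z=(u,\xi)u+\tfrac12\xi u^2.$$
The pairing $(Y_\xi p,p')$ is symmetric: it polarizes the quartic $2(u,u^2)(u,\xi)+\frac32(u^2u^2,\xi)$. We write $m,\Gamma,Y_y$ for the conjugate maps on $S^2\bar U$. By (9.2), $mY^0=22z$ and
$$mY_\xi p=120\,(\Gamma p)(\xi),\qquad\sum_i(Y_{\bar\epsilon_i}p)(\epsilon_i)=540\,mp,\tag{9.4}$$
where $(\epsilon_i)$ is an orthonormal basis of $U$.

We claim that
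$$G(p,y;\pi,\xi)=(\Gamma^{-1}Y_\xi p,\,Y_y\pi)$$
is symmetric in its three $U$-arguments $(p,y)$. By conjugation it is then also symmetric in $(\pi,\xi)$.

Take $p=u\otimes u$, $\pi=\eta\otimes\eta$ and $y=du$. We must show that the one-form $G$ is exact. Let $Y'^0,z'$ be the analogues of $Y^0,z$ for $Y_y\pi$. Then
$$G=(Y^0,Y'^0)+(22+22+98-144)(z,z').$$
Put
$$\alpha_1=(y(\eta\xi),\eta u^2),\quad\alpha_2=(y\eta^2,\xi u^2),\quad\alpha_3=(y,\eta)(u^2,\xi\eta),$$
$$\alpha_4=(y,\xi)(u^2,\eta^2),\quad\alpha_5=(y,\xi)(u,\eta)^2,$$
and $\alpha=\alpha_1-\alpha_2-\alpha_3+\alpha_4+\alpha_5$. Also put $h=C_\eta C_u$, $h'=C_\xi C_u$, $k=u\otimes\eta$ and $k'=u\otimes\xi$. Write $\simeq$ for equality modulo exact forms. Expansion gives
$$G\simeq\operatorname{Tr}(h'\,dh\,h)+\alpha.$$

Transposition shows that $\operatorname{Tr}(dh'\,h^2)=\operatorname{Tr}(h'h\,dh)$. Differentiating $\operatorname{Tr}(h'h^2)$ therefore gives $\operatorname{Tr}(h'\,dh\,h)\simeq\frac23\operatorname{Tr}(h'[dh,h])$.

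By (9.3), $\operatorname{Tr}\big((h'+k')[dh+dk,\,h+k]\big)=0$. Modulo exact forms, the seven terms other than $h'[dh,h]$ have the following traces.

| term | trace | term | trace |
|---|---|---|---|
| $k'[dh,h]$ | $\frac32\alpha_1$ | $k'[dh,k]$ | $\frac12(\alpha_4-\alpha_3)$ |
| $h'[dk,h]$ | $\frac12(\alpha_1-\alpha_2)$ | $k'[dk,h]$ | $\alpha_4+\frac12\alpha_3$ |
| $h'[dh,k]$ | $-\frac12\alpha_1-\alpha_2$ | $k'[dk,k]$ | $\frac32\alpha_5$ |
| $h'[dk,k]$ | $-\frac32\alpha_3$ | | |

Their sum is $\frac32\alpha$. Hence $G\simeq-\alpha+\alpha=0$, as claimed.

**Step 4: a joint eigenvector.** Put $Z_\xi=\Gamma^{-1}Y_\xi$ and $Z_y=\Gamma^{-1}Y_y$. For the Hermitian products defined by $\Gamma$, the adjoint of $Z_\xi$ is $Z_{\bar\xi}$.

The expression $(Z_\xi p,Y_yZ_\zeta p')$ is unchanged when $(\xi,p)$ and $(\zeta,p')$ are exchanged. By Step 3 it is symmetric in $(p,y)$ and in $(p',y)$, and hence in all five $U$-arguments. So it is symmetric in $\xi,\zeta$:
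$$Z_\xi Z_yZ_\zeta=Z_\zeta Z_yZ_\xi.$$

It follows that the operators $Z_yZ_\xi$ form a commuting family closed under adjoints. They are not all zero, by (9.4). Choose a joint eigenvector $\psi$ with nonzero eigenvalue. The displayed identity forces this eigenvalue, a positive semidefinite form in $(y,\xi)$, to have rank one. So there are a unit vector $r\in U$, a vector $\psi'\neq0$ and a number $c>0$ with
$$Z_\xi\psi=(r,\xi)\psi',\qquad Z_y\psi'=c\,(y,\bar r)\psi.$$

Now $G(\psi,y;\pi,\xi)=c\,(r,\xi)(y,\bar r)(\Gamma\psi,\pi)$ is symmetric in $(\pi,\xi)$. After scaling $\psi$, we therefore have $\Gamma\psi=r\otimes r$. In the same way $\Gamma\psi'=\kappa\,\bar r\otimes\bar r$ for some $\kappa\neq0$.

Since $m\psi=r^2/50$, equations (9.4) become $\kappa\bar r^2=120r$ and $\kappa\bar r=\frac{54}5r^2$. So $|r^2|^2=100/9$. Changing the phase of $r$, we may assume $r^2=\frac{10}3\bar r$.

**Step 5: the Ising vector.** Put $x=r+\bar r$ and $v=\frac9{28}r\circ\bar r$. By (9.1), $v\cdot x=\frac43x$ and $(v,v)=\frac37$. Also
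$$x\cdot x=\tfrac{20}9x+\tfrac{56}9v+\tfrac{10}3e.$$
Norton's inequality for $e+v$ and $x$ gives $(v,v\cdot v)\ge\frac67$. So the real vector $f=(5e+14v+9x)/32$ satisfies $(f,f)=\frac14$ and
$$(f,f\cdot f)\ge(100+2352+10692+3240)/32^3=\tfrac12.$$
Let $a$ maximize $(a,a\cdot a)$ on the real sphere $(a,a)=\frac14$. Then $a\cdot a=\sigma a$ with $\sigma\ge2$. So $2a/\sigma$ is a real Virasoro vector of central charge at most $\frac12$, and hence an Ising vector. ∎

## 10. Proof of Theorem B

The dichotomy in this section goes back to Tuite [T]. The use of an $\mathfrak{sl}_2$ Weyl reflection follows Paquette, Persson and Volpato [PPV]. For the resulting parafermions in $V^\natural$, see also [HKO, Vo].

The group $\operatorname{Aut}V$ is linear algebraic [DG] and is closed under $g\mapsto g^*=\theta g^{-1}\theta$. So it is the complexification of its unitary subgroup. Being nontrivial, it has elements of prime order. Let $p$ be the **least** such prime, and let $g$ be a unitary automorphism of order $p$. Then $g$ commutes with $\theta$.

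An algebraic group with a finite quotient of order divisible by a prime $\ell$ has an element of order $\ell$. By minimality of $p$,
$$\text{every automorphism normalizing }\langle g\rangle\text{ centralizes }g.\tag{10.1}$$

Let $T_g(\tau)=\operatorname{Tr}g\,q^{L_0-1}$, where now $q=e^{2\pi i\tau}$. Then $T_g(-1/\tau)$ is the character of the twisted module $V(g)$ [EMS].

We first check that the twisted modules have positive weights. Take a homogeneous quasi-primary eigenvector $v$ of $g$ with eigenvalue $\neq1$. By the commutator formula, the identity is a finite linear combination of commutators of modes of $v$ and $\theta v$. So finitely many of these modes map each $g$-eigenspace injectively into a sum of copies of the others.

Hence no eigenspace asymptotically carries the whole character, and $\limsup_{y\to0}|T_g(iy)|/T_1(iy)<1$. Thus $V(g)$ has positive lowest weight, and the same holds for each nontrivial power of $g$.

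We use the following results of [CM, EMS].

* The VOA $V^g$ is strongly rational. Its irreducible modules $M_\gamma$ are simple currents, indexed by a group $D$ of order $p^2$.
* The weights modulo $\mathbb Z$ define a quadratic form on $D$, with nondegenerate bilinear form $b$. Isotropic subgroups give strongly rational extensions.
* In *type zero*, $D=(\mathbb Z/p)^2$ with form $ij/p$, and $V(g^i)=\bigoplus_jM_{(i,j)}$.
* Otherwise no twisted module has integral weights. In that case $D=(\mathbb Z/2)^2$ if $p=2$. If $p$ is odd, then $D$ is cyclic, generated by any summand of a twisted module.

Simple current extensions are unique [DM1]. So an automorphism of $V^g$ that permutes the summands of $V$ extends to $V$.

**Lemma 10.1.** *Suppose that $\gamma\ne0$ has order $n$ and that $M_\gamma$ has lowest weight $h<1$. Then:*

1. *$h=1-1/n$, and the lowest weight space is one-dimensional;*
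2. *$V^g$ contains $K(\mathfrak{sl}_2,n)$;*
3. *some automorphism of $V^g$ acts on $D$ as the reflection $\delta\mapsto\delta+n\,b(\delta,\gamma)\gamma$.*

*Proof.* Take a vector $\alpha$ with $(\alpha,\alpha)=2(1-h)$, and write $\pi_\rho$ for the Fock modules of the Heisenberg algebra of $\mathbb C\alpha$. The lattice $\mathbb Zn\alpha$ is even, and
$$X=\bigoplus_{j\in\mathbb Z}M_{j\gamma}\otimes\pi_{j\alpha}$$
is a strongly rational simple current extension of $V^g\otimes V_{\mathbb Zn\alpha}$. The Lie algebra $X_1$ is reductive [DM1]. It has $\mathbb C\alpha$ as a Cartan subalgebra and $\alpha$ as a root. So $X_1=\mathfrak{sl}_2$, and the lowest weight space of $M_\gamma$ is one-dimensional.

Whenever $(\rho,\alpha)+b(\delta,\gamma)\in\mathbb Z$, the sum $\bigoplus_jM_{\delta+j\gamma}\otimes\pi_{\rho+j\alpha}$ is an $X$-module. Its $\mathfrak{sl}_2$-weight $(\rho,\alpha)/(1-h)$ must be an integer. Since $b(\cdot,\gamma)$ takes the value $1/n$, we get $1/(n(1-h))\in\mathbb Z$.

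For odd $n$, the number $n(1-h)$ is also an integer, so it equals 1. For $n=2$, the only other possibility is $h=\frac34$. This would make $2\alpha$ a root, which is impossible. So (1) holds.

By [DM3], $X_1$ generates the simple affine algebra of level $n$. The commutant of $\alpha$ in it is $K(\mathfrak{sl}_2,n)$, and the commutant of $\alpha$ in $X$ is $V^g$. This gives (2).

The Weyl reflection of $\mathfrak{sl}_2$ therefore preserves $V^g$. On the modules above, it sends the charge $\rho$ to $-\rho=\rho-n(\rho,\alpha)\alpha$. This gives (3). ∎

**The type is zero.** Suppose not. Then no $\gamma$ as in Lemma 10.1 exists. For $p=2$, this is because the twisted weights lie in $\frac14+\frac12\mathbb Z$. For odd $p$, the reflection would be $-1$ on $D$. It would extend to an automorphism of $V$ inverting $g$, contrary to (10.1).

So all twisted weights exceed 1, and $T_g(iy)\to0$ as $y\to0$. Borcherds's twisted denominator identity [B] uses only the central charge, the character and unitarity. It gives
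$$\Phi_n(T_g(\tau))=\sum_{ad=n,\ 0\le b<d}T_{g^a}\Big(\frac{a\tau+b}d\Big),$$
where the Faber polynomials $\Phi_n$ are defined by $\sum_n\Phi_n(z)q^n/n=-\log\big(q(T_g-z)\big)$.

Put $\tau=iy$. By modularity [EMS], each term on the right is a series in real powers of $e^{-2\pi/y}$. None has a constant term, because neither $V$ nor any $V(g^i)$ has vectors of weight one. Letting $y\to0$ gives $\Phi_n(0)=0$ for all $n$. Thus $T_g=q^{-1}$, contradicting $T_g(iy)\to0$.

**A dimension formula.** Let $V'=\bigoplus_iM_{(i,0)}$ be the orbifold. By Lemma 10.1, the only possible nonzero $\gamma$ with $h<1$ are $\gamma_i=(i,-i^{-1})$. Let $k$ be the number of these that do have $h<1$.

The function $f=\sum_{i=1}^{p-1}T_{g^i}$ is modular for $\Gamma_0(p)$, and
$$f(\tau)=(p-1)q^{-1}+O(q),\qquad f(-1/p\tau)=kq^{-1}+\dim V'_1+O(q).$$
Apply the residue theorem to $f(\tau)\big(pE_2(p\tau)-E_2(\tau)\big)d\tau$. This gives the standard formula
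$$\dim V'_1=24-\frac{24k}{p-1}.\tag{10.2}$$

**The case $k=0$.** The dual automorphism of $V'$ has order $p$ and no nonzero fixed vector in $V'_1$. So the reductive Lie algebra $V'_1$ is abelian, of dimension 24. By [DM2], $V'$ is the Leech lattice VOA.

Thus $V$ is the orbifold of the Leech lattice VOA by a lift of a fixed-point-free isometry of order $p$, and $p\in\{2,3,5,7,13\}$. All these orbifolds are isomorphic to $V^\natural$, by [FLM] and [ALY, §4].

**The case $k>0$.** The reflection in $\gamma_i$ sends $(0,1)$ to $(i^2,0)$. So $V'$ has the same character as $V$, and (10.2) gives $k=p-1$.

If $p\ge5$, the product of the reflections in $\gamma_1$ and $\gamma_2$ sends $(0,1)$ to $(0,4)$. It extends to an automorphism of $V$ that violates (10.1). Hence $p$ is 2 or 3.

For these primes, $\pm\gamma_1$ are the only nonzero elements with $h<1$. By uniqueness of simple current extensions, the subalgebra $K(\mathfrak{sl}_2,p)$ of Lemma 10.1 depends only on $V^g$. It is therefore preserved by $\theta$, and its conformal vector is real.

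For $p=2$, this vector is an Ising vector. For $p=3$, Proposition 9.1 supplies a real Ising vector. In both cases Theorem A gives $V\cong V^\natural$. ∎
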